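# Face Asymptotics and Scaling Limits for Deep Convex Layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convex layers of a Poisson sample of intensity $\lambda$ in $\mathbb R^d$ arise by repeatedly deleting the vertices of the convex hull. Calder and Smart found the limit shape of the layers and conjectured an asymptotic formula for the number of points on a single layer at depth of order $\lambda^{2/(d+1)}$. We prove this formula and its analogue for faces of every dimension. The result holds for uniform samples in an arbitrary convex body, for Gaussian samples, and for Hölder densities at every regular level of the limit shape. The constants are face intensities of a stationary festoon of parabolic surfaces, which is the common scaling limit of the deep layers.

## 1 Main results

Let $K\subset\mathbb R^d$, $d\ge2$, be a convex body and let $\phi$ be a positive Hölder continuous function on $K$. Let $\mathcal P_\lambda$ be a Poisson process of intensity $\lambda\phi(x)\,dx$. Its convex layers are
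$$K_{\lambda,1}:=\operatorname{conv}\mathcal P_\lambda,\qquad K_{\lambda,k+1}:=\operatorname{conv}(\mathcal P_\lambda\cap\operatorname{int}K_{\lambda,k}).$$
Write $f_j$ for the number of $j$-faces, and put $m:=d-1$ and $R:=\lambda^{1/(d+1)}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\lambda^{-p})$ for every $p$.

Dalal [12] showed that a uniform sample has on the order of $R^2$ layers. Calder and Smart [7] proved that there is a constant $\alpha=\alpha(d)>0$ such that, for every $\epsilon>0$, w.o.p.
$$\sup_x\big|R^{-2}\#\{k:x\in\operatorname{int}K_{\lambda,k}\}-\alpha H(x)\big|\le\epsilon.\tag{1.1}$$
Here $H$ is the unique viscosity solution of
$$\langle DH,\operatorname{cof}(-D^2H)DH\rangle=\phi^2\ \text{ in }\operatorname{int}K,\qquad H=0\ \text{ on }\partial K.\tag{1.2}$$

Call $t\in(0,\alpha\max H)$ *regular* if $H$ is $C^2$ with $DH\ne0$ near $\Sigma_t:=\{\alpha H=t\}$. Then $\Sigma_t$ is a convex hypersurface whose Gauss curvature $\kappa$ satisfies $\kappa|DH|^{d+1}=\phi^2$. Let $\Omega(t)$ be the total mass of the measure
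$$d\Omega_t:=\phi^{(d-1)/(d+1)}\kappa^{1/(d+1)}\,dS\quad\text{on }\Sigma_t.$$
The limit (1.1) determines the total number of points on $\epsilon R^2$ consecutive layers. Calder and Smart proposed the single-layer formula
$$R^{-m}f_0(K_{\lambda,\lfloor tR^2\rfloor})\longrightarrow\Omega(t)/\alpha\tag{1.3}$$
and left it open; see also [8, 9]. We prove (1.3) in Theorem 3.

Put $Q(v):=|v|^2/2$ for $v\in\mathbb R^m$. Let $W_0:=Q$. Given $W_{n-1}$, let $W_n$ be the lower convex hull of a unit-intensity Poisson process in the epigraph of $W_{n-1}$. The graph of $W_n-Q$ is a stationary festoon of inverted parabolic surfaces. Let $\nu_j(n)$ be the mean number of $j$-faces of $W_n$ per unit volume of $\mathbb R^m$. Convergence *modulo affine functions* means locally uniform convergence after subtracting the affine interpolant at the origin and the $m$ unit vectors.

**Theorem 1.** *As $n\to\infty$, $W_n$ converges in law, modulo affine functions, to a piecewise linear convex function $W^\infty_0$. For $0\le j\le d-1$, the intensity $F_{j,d}$ of its $j$-faces lies in $(0,\infty)$, and $\nu_j(n)\to F_{j,d}$. Moreover $F_{0,d}=1/\alpha$.*

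Let $t$ be regular and $x\in\Sigma_t$. Choose affine coordinates $(y,u)\in\mathbb R^m\times\mathbb R$ centered at $x$ such that the measure $\phi\,dx$ has density one at $x$, and $\Sigma_t$ is locally the graph $u=Q(y)+o(|y|^2)$. Define the scaling transform
$$T^{(\lambda)}(y,u):=(Ry,R^2u).\tag{1.4}$$
Let $U^{(\lambda)}_k$ be the function describing the lower boundary of $T^{(\lambda)}(K_{\lambda,k})$, equal to $+\infty$ off the projection of this polytope.

**Theorem 2.** *If $k/R^2\to t$, then $U_k^{(\lambda)}$ converges in law to $W_0^\infty$, modulo affine functions.*

**Theorem 3.** *Let $[t_1,t_2]$ consist of regular levels. For $0\le j\le d-1$ and $\epsilon>0$, w.o.p.*
$$\max_{t_1R^2\le k\le t_2R^2}\Big|\lambda^{-\frac{d-1}{d+1}}f_j(K_{\lambda,k})-F_{j,d}\,\Omega(k/R^2)\Big|\le\epsilon.$$
*In particular (1.3) holds almost surely as $\lambda\to\infty$ through the integers.*

In the two classical models no regularity hypothesis is needed.

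**Corollary 1.** *(a) Let $\phi\equiv1$ and let $K$ be any convex body. Let $K(s)$, $0<s<T$, be its maximal evolution with inward normal speed $\kappa^{1/(d+1)}$. Every $t\in(0,\alpha T)$ is regular, and $\Omega(t)$ is the affine surface area of $K(t/\alpha)$.*

*(b) Let $\phi$ be the standard normal density on $\mathbb R^d$, viewed as a function of the radius. Theorems 2 and 3 hold at all levels in $(0,\alpha H(0))$, with*
$$H(x)=\int_{|x|}^\infty\big(s^{d-1}\phi(s)^2\big)^{1/(d+1)}ds.$$

The method comes from the work of Calka and Yukich [11] on Gaussian polytopes and from its predecessor [10]. A parabolic rescaling turns the boundary into a stationary festoon, and face counts are shown to localize at a random radius with light tails. Deep layers present two new difficulties. First, their localization radius must be controlled uniformly in the number of peeling steps. Second, (1.1) is compatible with face counts that oscillate from one layer to the next. We handle both by representing the rescaled layers as value functions of a control problem for martingales. The difference of two evolutions then averages out, and the layers forget their past.

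*Remarks.* (i) *Theorems 1 and 2: related work.* Calka and Quilan [8, 9] obtain expectation and variance asymptotics for the $n$-th layer in a ball and in a simple polytope, with $n$ fixed. Their expectation constants for the unit ball are $|\mathbb S^{d-1}|\nu_j(n)$. Theorem 1 shows that these converge and links their limit to $\alpha$. The recent work [16] on strongly convex hulls also concerns a fixed number of layers.

(ii) *Theorem 3: scope.* The limit (1.1) needs only a continuous density. We use Hölder continuity, and we make no claim at irregular levels.

(iii) *Binomial input.* Conditioning a Poisson sample of mean size $n$ to have $n$ points multiplies probabilities by $O(\sqrt n)$. So Theorem 3 also holds for i.i.d. samples.

(iv) *Sources of the techniques.* The iteration over scales follows Avellaneda and Lin [3], Armstrong and Smart [2], and Savin [17]. The reflection argument goes back to [13, 14], with discrete versions in [6, 15]. The time-stepping in Lemma 4.1 is the monotone scheme argument of [5]. The backward construction of $W^\infty$ parallels that of stationary solutions of Burgers' equation [4].

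Section 2 introduces the control problem and a general result for face measures. Section 3 treats paraboloids and the rescaled layers. Section 4 proves localization, and Section 5 contains the proofs of the main results.

## 2 Iterated festoons and a general result

Constants $C$ may change from line to line. They depend only on $d$, except in statements about $\mathcal P_\lambda$.

**2.1. Lifts.** We work with lower semicontinuous convex functions $U:\mathbb R^m\to(-\infty,\infty]$ of superlinear growth. Let $\chi\subset\mathbb R^m\times[0,\infty)$ be locally finite. A point $(v,h)\in\chi$ has *mark* $h$ and *lift* $(v,U(v)+h)$. The lower convex hull of the lifts is
$$\Phi_\chi U(v):=\inf\Big\{\sum_lp_l\big(U(v_l)+h_l\big):\ (v_l,h_l)\in\chi,\ p_l>0,\ \sum_lp_l=1,\ \sum_lp_lv_l=v\Big\}.\tag{2.1}$$
By superlinearity, the infimum is attained when finite and $\Phi_\chi U$ lies in the same class. The operator $\Phi_\chi$ is monotone, commutes with the addition of affine functions, and satisfies $\Phi_\chi U\ge U$. For a minimizer in (2.1), the lifts lie on the graph of $\Phi_\chi U$, and $\Phi_\chi U$ is affine on $\operatorname{conv}\{v_l\}$.

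Let $\omega_k$, $k\in\mathbb Z$, be independent unit-intensity Poisson processes on $\mathbb R^m\times[0,\infty)$, and put $\Phi_k:=\Phi_{\omega_k}$. Lifting preserves volume, so we may take $W_n=\Phi_n\cdots\Phi_1Q$.

**2.2. Walks.** Suppose that $U_i=\Phi_{\chi_i}U_{i-1}$. A *walk* from $(k,x)$ to time $j<k$ is a finitely valued martingale $M_k=x,M_{k-1},\dots,M_j$, together with marks $h_i$ such that $(M_{i-1},h_i)\in\chi_i$. We write $\mathbf P,\mathbf E$ for its law and expectation, with the point sets held fixed. Its *cost* is $\mathbf E\sum_i h_i$. Iterating (2.1) gives
$$U_k(x)=\min_M\{\operatorname{cost}(M)+\mathbf EU_j(M_j)\}.\tag{2.2}$$
A walk is *optimal* for $U$ if each of its steps is a minimizer in (2.1). The set of walks and their costs do not depend on $U_j$.

**2.3. Limit theory for face measures.** Let $\mu^j_{\lambda,k}$ put unit mass at the centroid of each $j$-face of $K_{\lambda,k}$.

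**Theorem 4.** *Let $t$ be regular, let $g:\mathbb R^d\to\mathbb R$ be continuous, and let $\epsilon>0$. There is $\tau>0$ such that w.o.p., for all $k$ with $|k/R^2-t|\le\tau$,*
$$\Big|R^{-m}\int g\,d\mu^j_{\lambda,k}-F_{j,d}\int g\,d\Omega_t\Big|\le\epsilon.$$

Theorem 3 follows by taking $g\equiv1$ and using compactness of $[t_1,t_2]$ and continuity of $\Omega$.

## 3 Scaling transformations

**3.1. Solutions on cylinders.** Let $B(v,r)$ be the closed ball in $\mathbb R^m$, and put $B_r:=B(0,r)$. Time intervals consist of integers. A *solution* on $[j,k]\times D$, where $D$ is a ball, is a sequence satisfying
$$U_i=\Phi_{\chi_i}U_{i-1},\qquad j<i\le k,$$
where $\chi_i$ agrees with $\omega_i$ above $D$ and is arbitrary elsewhere. For a *weighted solution*, each $(v,h)\in\omega_i$ above $D$ is replaced by $(v,b_i(v)h)$, with weights $b_i(v)\in[\frac12,2]$.

Events defined by quantifying over solutions depend only on $\omega$ in the cylinder. They are built from projections of Borel sets, and so are measurable after completion.

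**Lemma 3.1.** *(a) Suppose that $U_i$ is within $E$ of a quadratic polynomial with Hessian at least $I/2$ on $B(v,6\sqrt E)$. Then optimal steps from $(i,v)$, and the projections of the faces of $U_i$ above $v$, stay in that ball.*

*(b) Let $U,V$ be solutions on $[j,k]\times D$, with $V$ finite there. If $U_j\ge V_j$ on $D$ and $U_{i-1}\ge V_i$ on $\partial D$ for all $j<i\le k$, then $U\ge V$ on the cylinder.*

*(c) If $U$ is a weighted solution on $[j,k]\times D$ with $|b-1|\le\epsilon\le\frac12$, there is a solution $\tilde U$ with $|\tilde U_i-U_i|\le2\epsilon(U_i-U_j)$ wherever $U_i$ is finite.*

*Proof.* (a) On a segment of length $6\sqrt E$, the midpoint second difference of the polynomial exceeds $4E$. So $U_i$ cannot be affine on it.

(b) Assume $U_{i-1}\ge V_{i-1}$ on $D$ and let $v\in D$. We may assume $U_{i-1}(v)<V_i(v)$, so that $v$ is an interior point. Let $\mathfrak a$ be an affine function supporting $V_i$ at $v$. Above $D$, all lifts for $U_{i-1}$ lie on or above $\mathfrak a$. On $\partial D$ we have $U_{i-1}\ge\mathfrak a$, while $U_{i-1}(v)<\mathfrak a(v)$. Convexity gives $U_{i-1}\ge\mathfrak a$ outside $D$. Hence $U_i\ge\mathfrak a$.

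(c) Start from $U_j$ and remove the weights above $D$. By Jensen's inequality, an optimal walk from $(i,v)$ costs at most $(U_i-U_j)(v)$. Using it for $\tilde U$ gives $\tilde U_i-U_j\le(1+2\epsilon)(U_i-U_j)$. The same holds with the roles reversed. ∎

**3.2. Paraboloids.**

**Lemma 3.2.** *There is $c_*\in(0,\infty)$ such that $\|W_n(0)-c_*n\|_p\le C_pn^{1-1/(4d)}$ for all $p<\infty$.*

*Proof.* Partition $\mathbb R^m$ into cubes of side $s\le1$, and select the lowest point of $\omega_k$ above each cube. Every $v$ lies in the convex hull of the positions selected in the adjacent cubes. So if $U$ is $\Lambda$-Lipschitz on $B_{3\sqrt m}$, then
$$\sup_{B_1}(\Phi_kU-U)\le C\Lambda s+h^*,\qquad\|h^*\|_p\le C_ps^{-m}\log(2/s),\tag{3.1}$$
where $h^*$ is the largest mark involved. In particular $W_1(0)$ has all moments.

Let $M$ be optimal for $\tilde W:=\Phi_{n+j}\cdots\Phi_{j+1}Q$ at $0$. By (2.2),
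$$W_{n+j}(0)\le\tilde W(0)+\mathbf E(W_j-Q)(M_j).$$
The law of $M$ is independent of the stationary field $W_j-Q$. Hence $\|W_n(0)\|_p$ is subadditive in $n$ and is at most $C_pn$. In particular $e_n:=\mathbb EW_n(0)$ satisfies $e_n/n\to c_*:=\inf_n e_n/n$.

By orthogonality of martingale increments, $W_n(0)$ is an average of sums $\sum_i(h_i+Q(v_i-v_{i+1}))$, where $(v_i,h_i)\in\omega_i$ and $v_{n+1}=0$. By the Mecke formula, the expected number of such sums below $n/a$ is at most $(e(2\pi/a)^{m/2}/a)^n$. This tends to zero for large $a$, so $c_*>0$.

For $j\le n$, the nonnegative convex function $W_j$ is bounded on a cube of side $C\sqrt n$ by its values at the corners. So its Lipschitz constant on $B_{3\sqrt m}$ has $L^p$ norm at most $C_p\sqrt n$. Taking $s=n^{-1/(2d)}$ in (3.1) gives
$$\big\|\sup_{B_1}(W_j-W_{j-1})\big\|_p\le C_pn^{m/(2d)}\log(2n).\tag{3.2}$$

Now let $M$ be optimal for $W_n(0)$, so that $\mathbf E|M_j|^2\le2W_n(0)$. For a stationary field $Y\ge0$ and $\epsilon>0$, we have for large $q$
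$$\|\mathbf EY(M_j)\|_p\le C_{p,q,\epsilon}\,n^\epsilon\big\|\sup_{B_1}Y\big\|_q.\tag{3.3}$$
Indeed, bound the $q$-th moment of $\sup_vY(v)(1+|v|)^{-\epsilon}$ by a sum over unit balls, and apply Hölder's inequality.

Replacing $\omega_j$ by an independent copy $\omega_j'$ increases $W_n(0)$ by at most $\mathbf E(\Phi_{\omega_j'}W_{j-1}-W_{j-1})(M_j)$. By symmetry, (3.2), (3.3) and Burkholder's inequality,
$$\|W_n(0)-e_n\|_p\le C_pn^{1-1/(3d)}.$$
The Lipschitz bound gives the same estimate for $\sup_{B_1}Y$, where $Y:=|W_n-Q-e_n|$. Apply (2.2) and (3.3) to the optimal walk from $(2n,0)$ to time $n$. This yields $e_{2n}\ge2e_n-Cn^{1-1/(4d)}$. Summing along $n,2n,4n,\dots$ gives $0\le e_n-c_*n\le Cn^{1-1/(4d)}$. ∎

For a symmetric matrix $X$ put $Q_X(v):=\langle Xv,v\rangle/2$, and for $X>0$ put
$$G(X):=c_*(\det X)^{1/(d+1)}.$$
A *quadratic profile* is a function $P_i(v)=Q_X(v)+iG(X)+\mathfrak a(v)$, with $I/2\le X\le2I$ and $\mathfrak a$ affine. Write $P^a$ for the profile with $X=(1+a)I$ and $\mathfrak a=0$.

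A cylinder has *accuracy* $E$ if the following holds. For every quadratic profile $P$ and every starting time $j$ in the cylinder, there is a solution $V$ with $V_j=P_j$ and $|V-P|\le E$ on the rest of the cylinder. We call $V$ a *reference solution*.

For a lattice point $z=(k,v)\in\mathbb Z\times\mathbb Z^m$, put
$$\mathcal C(z,r):=[k-r^2,k]\times B(v,r),\qquad\mathcal C_r:=\mathcal C(0,r),\qquad\beta:=1/(8d).$$
We call $\mathcal C(z,r)$ *good* if it has accuracy $r^{2-2\beta}$.

**Lemma 3.3.** *Except with probability $O(r^{-p})$, for every $p$, we have*
$$|\Phi_i\cdots\Phi_{j+1}P_j-P_i|\le r^{2-2\beta}\quad\text{on }B_r$$
*for all quadratic profiles $P$ and all $-r^2\le j\le i\le0$. In particular $\mathcal C_r$ is then good.*

*Proof.* The map $(v,h)\mapsto(Av,sh)$ with $s\det A=1$ preserves the law of $\omega$. It sends $Q$ to $Q_X$, where $X=s(AA^{\mathsf T})^{-1}$ and $\det X=s^{d+1}$. So for fixed $X,i,j,v$, Lemma 3.2 bounds the $L^p$ norm of the error by $C_pr^{2-4\beta}$. Take a union bound over $i,j$, over lattice points $v\in B_{2r}$, and over a $1/r$-net of matrices.

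The quantity
$$\Phi_i\cdots\Phi_{j+1}Q_X(v)-Q_X(v)=\min_M\{\operatorname{cost}(M)+\mathbf EQ_X(M_j-v)\}$$
is monotone in $X$, which extends the bound to all $X$. Convexity extends it to all $v$, at the price of a constant factor. ∎

**3.3. The rescaled layers.** A *scale* is an integer power $2^n$, $n\ge0$. We say that $U$ is *$\delta$-flat* on $\mathcal C(z,r)$ if $|U-P^0-\mathfrak a|\le\delta r^2$ there for some affine function $\mathfrak a(v)$.

A $\delta$-flat weighted solution on $\mathcal C(z,r)$ is *$\delta$-tame* if there are numbers $\epsilon_\ell\ge0$, indexed by the scales $\ell\le r$, such that $\sum_\ell\epsilon_\ell\le\delta$ and
$$|b-1|\le\epsilon_\ell\text{ on }\mathcal C(z,\ell)\quad\text{whenever }U\text{ is }1\text{-flat on }\mathcal C(z,\ell).$$
Every $\delta$-flat solution is $\delta$-tame.

**Lemma 3.4.** *We have $c_*=1/\alpha$. Fix a regular level $t$, a point $x\in\Sigma_t$ and $\delta>0$. One can couple $U^{(\lambda)}$ with $\omega$, and choose $\tau>0$, so that the following holds w.o.p. Let $r$ be the largest scale below $\tau R$. For every lattice point $z=(k,v)$ with $|k-tR^2|\le\tau R^2$ and $|v|\le\tau R$, there is $b_z$ with $|b_z-1|\le\delta$ such that $U^{(\lambda)}/b_z$ is $\delta$-tame on $\mathcal C(z,r)$.*

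*Proof.* Write $U=U^{(\lambda)}$, and let $\tilde\phi$ be the intensity of $T^{(\lambda)}\mathcal P_\lambda$. By the Mecke formula, given the first $k-1$ layers, the remaining points form a Poisson process in the interior of the last one. Generate this process afresh from $\omega_k$ by sending $(v,h)$ to the point $(v,u)$ with
$$\int_{U_{k-1}(v)}^u\tilde\phi(v,u')\,du'=h,$$
whenever such a point exists in the layer. This preserves the law of the sequence of layers.

For $U_k(v)<\infty$, let $1/b_k(v)$ be the mean of $\tilde\phi(v,\cdot)$ over $[U_{k-1}(v),U_k(v)]$. Then $b_k(v)h\ge(U_k-U_{k-1})(v)$ for $(v,h)\in\omega_k$, with equality at the vertices of $U_k$. Hence
$$U_k=\Phi_{\chi_k}U_{k-1},\qquad\chi_k:=\{(v,b_k(v)h):(v,h)\in\omega_k,\ U_k(v)<\infty\}.$$

Near $x$, the surfaces $\Sigma_s$ are graphs $u=\Psi(s,y)$, with $\Psi\in C^2$ and $D_y^2\Psi(t,0)=I$. Equation (1.2) is affine invariant when $\phi$ transforms as a density, so $\partial_s\Psi(t,0)=1/\alpha$. By (1.1), w.o.p. $R^{-2}U_i(Ry)$ is within any prescribed constant of $\Psi(i/R^2,y)$ near $(t,0)$. For small $\tau$, Taylor's formula gives $\delta$-flatness of $U$ on $\mathcal C(z,r)$, with $1/\alpha$ in place of $c_*$.

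Apply this to the uniform density in a ball, where $H$ is smooth off the center and $b\equiv1$. Fix a small $a>0$. After subtracting an affine function, compare $U$ for $a^2r^2$ steps with the reference solutions starting from $(1\pm a)Q\pm\delta r^2$. The boundary conditions in Lemma 3.1(b) hold since $a^2\ll a$. Evaluating at the center gives
$$G((1-a)I)-3\delta/a^2\le1/\alpha\le G((1+a)I)+3\delta/a^2.$$
Letting $\delta\to0$ and then $a\to0$ shows that $c_*=1/\alpha$.

Finally take $b_z:=b_k(v)$. The functions $U_i$ are $CR$-Lipschitz in the region considered. If $U/b_z$ is $1$-flat on $\mathcal C(z,\ell)$, the graphs over that cylinder therefore occupy a set of diameter at most $C\ell/R$ in the original coordinates. So we may take $\epsilon_\ell=C(\ell/R)^\gamma$, where $\gamma$ is the Hölder exponent of $\phi$. Both $\sum_\ell\epsilon_\ell$ and $|b_z-1|$ are small when $\tau$ is small. ∎

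## 4 Properties of the rescaled layers

**4.1. Optimal walks are nearly Gaussian.** Put $\sigma^2:=2c_*/(d+1)$, so that
$$G(I+X)=c_*+\tfrac12\sigma^2\operatorname{tr}X+O(|X|^2).$$
Let $Z$ be standard normal in $\mathbb R^m$. An $n$-step walk from $(k,x)$ is *$\epsilon$-Gaussian* if $(M_{k-n}-x)/\sqrt n$ is within $\epsilon$ of $\sigma Z$ in the $1$-Wasserstein distance.

**Lemma 4.1.** *Let $N\ge1$. For every $A\ge A_0(N)$ there is $\eta>0$ with the following property. Let $n\ge1/\eta$ and $D=B(x,A\sqrt n)$, and let $[k-n,k]\times D$ have accuracy $\eta n$. Let $U$ be a solution there such that, for an affine function $\mathfrak a$,*
$$U_{k-n}\ge Q+\mathfrak a-\eta n\ \text{ on }D,\qquad U_k(x)\le(Q+\mathfrak a)(x)+(c_*+\eta)n.$$
*Then every optimal $n$-step walk from $(k,x)$ is $A^{-N}$-Gaussian.*

*Proof.* Normalize $x=0$ and $\mathfrak a=0$. Divide lengths by $\sqrt n$, and heights and times by $n$, so that time runs through $[0,1]$. Let $u$ be the initial function and let $\mu$ be the law of the endpoint of the walk. Put $\epsilon:=A^{-N}/4$ and $a:=\epsilon^4$.

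Let $g$ be a mollification at scale $\epsilon$ of a $1$-Lipschitz function, with $g(0)=0$. Let $g_t(v)$ be the mean of $g(v+\sigma\sqrt tZ)$. It suffices to show that $\int g\,d\mu\ge g_1(0)-\epsilon$.

Let $V$ evolve by the same point sets as $U$, starting from the convex envelope of $u+ag$. By (2.2),
$$V_1(0)\le c_*+\eta+a\int g\,d\mu.\tag{4.1}$$
Since $u(0)\le c_*+\eta$, convexity gives $u(v)\ge A|v|/3$ outside $B_A$. The function $Q+ag$ is convex. Its tangent planes at points of $B_{A/4}$, lowered by $\eta$, therefore lie below $u+ag$ everywhere. Thus $V_0\ge Q+ag-\eta$ on $B_{A/4}$.

For a large constant $C_1$, define
$$\psi_t:=Q+c_*t+ag_t-C_1\epsilon^6t-q_t,\qquad q_t(v):=C_1\exp\Big(t+\frac{\sqrt{1+|v|^2}-A/4}{\sqrt A}\Big).$$
On $[0,1]\times B_{A/4}$ we have $|aD^2g_t|\le C\epsilon^3$, $|D^2q_t|\le Cq_t/\sqrt A$ and $\partial_tq_t=q_t\le C$. For large $A$ it follows that $D^2\psi_t$ is close to $I$ and
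$$\partial_t\psi_t\le G(D^2\psi_t).$$
For $A/4-1\le|v|\le A/4$ we have $\psi_t\le Q+ag\le V_t+\eta$.

Suppose that $V_t\ge\psi_t-e$ on $B_{A/4}$. Fix $|v|\le A/4-1$ and a small $\varrho=\varrho(A,N)$. Let $P$ be the second order Taylor polynomial of $\psi_t$ at $v$, minus $\sqrt\varrho\,|\cdot-v|^2$. Then $\psi_t\ge P$ on $B(v,\varrho)$, with a gap of at least $\varrho^{5/2}/2$ on the boundary.

In time $\tau\le\varrho^3$, the reference solution starting from $P-e$ rises by at most $C\varrho^3+\eta$, which is less than this gap. Lemma 3.1(b) gives
$$V_{t+\tau}(v)\ge\psi_t(v)-e+\tau G(D^2P)-\eta\ge\psi_{t+\tau}(v)-e-C_{A,N}\tau\sqrt\varrho-\eta.$$
Iterate this $O(\varrho^{-3})$ times, choosing first $\varrho$ and then $\eta$ small. We obtain $V_1(0)\ge\psi_1(0)-\epsilon^6$. Since $q_1(0)\le Ce^{-\sqrt A/4}\le\epsilon^6$, (4.1) gives $\int g\,d\mu\ge g_1(0)-C\epsilon^2$. ∎

**4.2. Differences of solutions.** In this subsection $U,U'$ are $\delta$-flat solutions on a good cylinder $\mathcal C_r$, with $\delta$ small and $|U-U'|\le E$ there. Put $w:=(U-U')/E$ on $\mathcal C_r$, and $w:=0$ for $|v|>r$.

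Let $M,M'$ be optimal walks for $U,U'$ from $(k,x)\in\mathcal C_{r/2}$, with $n\le r^2/2$ steps. Say that a walk *exits* if it leaves $B(x,r/8)$. By Lemma 3.1(a), up to its exit each walk uses only points common to both solutions. By (2.1), $w$ is until then a supermartingale along $M$ and a submartingale along $M'$. Hence
$$\mathbf Ew_{k-n}(M_{k-n})-2\mathbf P[M\text{ exits}]\le w_k(x)\le\mathbf Ew_{k-n}(M'_{k-n})+2\mathbf P[M'\text{ exits}].\tag{4.2}$$
Doob's inequality gives, for either walk,
$$\mathbf P[M\text{ exits}]\le\frac{16}r\,\mathbf E\big(|M_{k-n}-x|-r/16\big)_+.\tag{4.3}$$

For a large constant $\Lambda$, define
$$\Gamma_k(x):=\frac{24}r\Big(\max(|x|,\sqrt{|k|})-\frac r4\Big)_+,\qquad\Theta_k(x,y):=\Lambda\Big(\frac{|x-y|}r\Big)^{1/2}+\Gamma_k(x)+\Gamma_k(y),$$
$$S:=\sup\{w_k(x)-w_k(y)-\Theta_k(x,y):\ -r^2\le k\le0,\ x,y\in\mathbb R^m\}\ge0.$$
If $S>0$, it is attained at a triple $(k,x,y)$ with $(k,x),(k,y)\in\mathcal C_{r/3}$ and $|x-y|\le4r/\Lambda^2$. Call such a triple *extremal*.

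**Lemma 4.2.** *There is $\epsilon_1>0$ such that the following holds for all large $\Lambda$. Let $(k,x,y)$ be extremal, with $s:=|x-y|\ge1$, and put $n:=\lceil s^2\rceil$. Optimal $n$-step walks for $U'$ from $(k,x)$ and for $U$ from $(k,y)$ cannot both be $\epsilon_1$-Gaussian.*

*Proof.* Couple Brownian motions from $x$ and $y$ by reflection until they meet. Their distance is a martingale, and by time $\sigma^2n$ it vanishes with probability at least some $p=p(d)>0$. Its square root then has mean at most $\sqrt{(1-p)s}$.

If both walks are $\epsilon_1$-Gaussian with $\epsilon_1$ small, their endpoints $M',M$ can thus be coupled so that $\mathbf E|M'-M|^{1/2}\le(1-c_1)\sqrt s$, where $c_1=c_1(d)>0$. By (4.2) and (4.3),
$$S+\Theta_k(x,y)\le S+\mathbf E\Theta_{k-n}(M',M)+Cs/r.$$
So $c_1\Lambda(s/r)^{1/2}\le Cs/r$ with $C$ independent of $\Lambda$. This is false for large $\Lambda$. ∎

Let $A_1:=\max(A_0(1),1/\epsilon_1)$, and fix $\Lambda$ as in Lemma 4.2 with $\Lambda^2\ge128A_1$. Then $A_1\sqrt n\le r/16$ in that lemma.

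**Lemma 4.3.** *Let $\theta>0$ be sufficiently small. If $\delta$, $1/r$ and $S$ are small enough in terms of $\theta$, there are an affine function $\mathfrak a$ and a symmetric matrix $Y$ with $|Y|\le\theta^{-\beta/4}r^{-2}$ such that*
$$\big|w_k-\mathfrak a-Q_Y-\tfrac12\sigma^2k\operatorname{tr}Y\big|\le\theta^{5/2}\quad\text{on }\mathcal C_{\theta r}.$$

*Proof.* Put $A:=\theta^{-\beta/12}$, $N:=96/\beta$ and $k_0:=-\lfloor(r/(16A))^2\rfloor$. By Lemma 4.1, optimal walks from $\mathcal C_{\theta r}$ to time $k_0$ are $\theta^8$-Gaussian. By (4.3), they exit with probability at most $C\theta^8$.

The function
$$\tilde w(x):=\min\Big(1,\ \inf_{y\in B_{r/4}}\big\{w_{k_0}(y)+\Lambda(|x-y|/r)^{1/2}\big\}\Big)$$
is $\frac12$-Hölder with constant $\Lambda r^{-1/2}$, and is within $S$ of $w_{k_0}$ on $B_{r/4}$. By (4.2), on $\mathcal C_{\theta r}$ the value $w_k(x)$ is within $C\theta^4+S$ of the mean of $\tilde w(x+\sigma\sqrt{k-k_0}\,Z)$.

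This mean solves the heat equation with generator $\frac12\sigma^2\Delta$. Its spatial derivatives of order $l\le4$ are bounded by $C(A/r)^l$. Its Taylor expansion at the origin has the stated form, with error at most $C(A\theta)^3$. ∎

Fix from now on a small $\theta$ such that $1/\theta$ is a scale.

**4.3. Flatness at all scales.**

**Lemma 4.4.** *There is $\delta_0>0$ with the following property. Let $\mathcal C_r$ be good, with $r\ge1/\delta_0$. Let $P$ be a quadratic profile with Hessian $X$, where $|X-I|\le\delta_0$. Let $U$ be a solution with*
$$|U-P|\le E/2\ \text{ on }\mathcal C_r,\qquad r^{2-\beta}\le E\le\delta_0r^2.$$
*Then $|U-P'|\le\theta^2E/4$ on $\mathcal C_{\theta r}$, for a quadratic profile $P'$ whose Hessian is within $CE/r^2$ of $X$.*

*Proof.* Here $o(1)$ refers to $\delta_0\to0$. Let $U'$ be the reference solution for $P$, and use the notation of Section 4.2. Put $\rho:=(E/r^2)^{3/5}r$. Then
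$$r^{2-2\beta}=o(\rho^2),\qquad\rho^2=o(E),\qquad E(s/r)^{1/2}=o(s^2)\ \text{ for }s\ge\rho.$$
We show that $S=o(1)$. Let $(k,x,y)$ be extremal and put $s:=|x-y|$.

Suppose that $s\ge\rho$, and put $n:=\lceil s^2\rceil$. By Lemma 4.1, an optimal walk for $U'$ from $(k,x)$ is $\epsilon_1$-Gaussian. Let $M'$ be its endpoint. Take expectations in
$$w_{k-n}(M')-w_{k-n}(y')\le S+\Theta_{k-n}(M',y')$$
and use (4.2). This gives
$$w_{k-n}(y')\ge w_k(y)-C(s/r)^{1/2},\qquad y'\in B(y,A_1\sqrt n).$$
Thus $U_{k-n}\ge U'_{k-n}+Ew_k(y)-o(n)$ on this ball, while $U_k(y)=U_k'(y)+Ew_k(y)$. So Lemma 4.1 also applies to $U$ at $(k,y)$. This contradicts Lemma 4.2.

Hence $s<\rho$. Since $U_k$ is convex and $U'_k$ is within $r^{2-2\beta}$ of $P_k$,
$$S\le w_k(x)-w_k(y)\le w_k(2x-y)-w_k(x)+C\rho^2/E.$$
By extremality, the right side is at most
$$\Theta_k(2x-y,y)-\Theta_k(x,y)+C\rho^2/E=o(1).$$

Now apply Lemma 4.3, and let $P'$ have Hessian $X+EY$. The conclusion follows because $r^{2-2\beta}=o(E)$ and
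$$G(X+EY)-G(X)=\tfrac12\sigma^2E\operatorname{tr}Y+o(E/r^2).\qquad∎$$

**Proposition 4.5.** *Let $L\le r$ be sufficiently large scales, and let $\mathcal C(z,\ell)$ be good for all scales $\ell\in[L,r]$. If $\delta$ is sufficiently small and $U$ is $\delta$-tame on $\mathcal C(z,r)$, then $U$ is $C(\delta+\ell^{-\beta})$-flat on each of these cylinders.*

*Proof.* For $\ell=r,\theta r,\theta^2r,\dots$ we construct quadratic profiles, with Hessians $X_\ell$, that lie within $a_\ell\ell^2$ of $U$ on $\mathcal C(z,\ell)$. Start with $a_r=\delta$ and $X_r=I$.

At scale $\ell$, Lemma 3.1(c) provides a solution within $C\epsilon_\ell\ell^2$ of $U$. Apply Lemma 4.4 to it, with $E=2(a_\ell+C\epsilon_\ell+\ell^{-\beta})\ell^2$. We may then take
$$a_{\theta\ell}=\tfrac12a_\ell+C(\epsilon_\ell+\ell^{-\beta}),\qquad|X_{\theta\ell}-X_\ell|\le C(a_\ell+\epsilon_\ell+\ell^{-\beta}).$$
Summation gives $a_\ell+|X_\ell-I|\le C(\delta+\ell^{-\beta})$. This keeps the hypotheses valid throughout the induction. Passing to intermediate scales costs a factor $\theta^{-2}$. ∎

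**4.4. Optimal walks meet.** Lemma 4.4 only treats differences of size at least $r^{2-\beta}$. To treat arbitrarily small differences, we find points that all nearby optimal walks visit with appreciable probability.

Let $\zeta>0$ be small and let $L_*$ be a large scale. Both depend only on $d$ and are fixed in the next proof. A lattice point $(j,v_*)$ is a *well of range $s$* if the following hold.

- **(W1)** The cylinders $\mathcal C((j-1,v_*),\ell)$ and $\mathcal C((j+\ell^2,v_*),\ell)$ are good for all scales $\ell\in[L_*,s]$.
- **(W2)** Exactly one point $(v^\circ,h^\circ)$ of $\omega_j$ satisfies $h<L_*^2-\zeta|v-v_*|^2$, and it lies in $B(v_*,1)\times[0,1]$.
- **(W3)** For every scale $\ell\in[L_*,s]$, each unit lattice cube meeting $B(v_*,\ell)$ carries a point of $\omega_j$ with mark in $[L_*^2,L_*^2+\ell]$.

These three events are independent. By Lemma 3.3, for large $L_*$ their intersection has probability at least some $p_0>0$ independent of $s$.

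**Lemma 4.6.** *There are $C_0\ge1$ and $\delta>0$ with the following property. Let $\rho$ be a large scale, let $(j,v_*)$ be a well of range $s=\rho^2$, and put $k:=j+\rho^2$. Let $U$ be a $\delta$-flat solution on $\mathcal C((k,v_*),2s)$. Every optimal walk from $(k,x)$ with $|x-v_*|\le3\rho$ satisfies*
$$\mathbf P[M_{j-1}=v^\circ]\ge\rho^{-C_0}.$$

*Proof.* Take $(j,v_*)=(0,0)$ and write $L=L_*$. We choose $\zeta$ small, then $L$ large and $\delta$ small.

Apply Proposition 4.5 at $(-1,0)$, and sum the differences between the affine functions obtained at successive scales. After subtracting a single affine function from $U$,
$$|U_{-1}(v)-Q(v)|\le\zeta(L^2+|v|^2)\ \text{ on }B_s,\qquad|U-P^0|\le\zeta s^2\ \text{ on }\mathcal C((k,0),2s).\tag{4.4}$$
Let $U^+$ be the evolution obtained by raising the mark $h^\circ$ to $L^2$. By (2.2), $U\le U^+\le U+L^2$. More precisely,
$$U_k^+(x)-U_k(x)\le L^2\,\mathbf P[M_{-1}=v^\circ].\tag{4.5}$$
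It remains to bound the left side from below.

On $B_{s/2}$ we have
$$(1-4\zeta)Q+(1-2\zeta)L^2\le U_0^+\le(1+4\zeta)Q+(1+2\zeta)L^2.\tag{4.6}$$
For the lower bound, optimal steps stay in $B_s$ by Lemma 3.1(a), and all lifts above $B_s$ obey this bound by (W2) and (4.4). For the upper bound, use the points that (W3) provides in adjacent cubes.

We claim that, for scales $\ell\in[L,s/2]$,
$$|U^+-L^2-P^0|\le C\zeta\ell^2\quad\text{on }[0,\ell^2\wedge k]\times B_\ell.\tag{4.7}$$
Put $a_{s/2}:=C\zeta$ and $a_{\ell/2}:=a_\ell+C\ell^{-2\beta}$. By descending induction on $\ell$,
$$U^+\le P^{a_\ell}+(1+2\zeta)L^2+\ell^{2-2\beta}\quad\text{on }[0,\ell^2\wedge k]\times B_\ell.$$
Indeed, apply Lemma 3.1(b) with the reference solution for $P^{a_\ell}+(1+2\zeta)L^2$, which exists by (W1). The initial condition is (4.6). The boundary condition follows from (4.4) at the first scale. At each later scale it follows from the previous bound, since the increase in $a_\ell$ absorbs the errors. The lower bound is obtained in the same way from $P^{-a_\ell}+(1-2\zeta)L^2$. Since $a_\ell\le C\zeta+CL^{-2\beta}$, this proves (4.7).

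Consider an optimal walk for $U^+$ which is in $B_{3\ell}$ at time $\ell^2$, for a scale $\ell\in[L,\rho]$. Run it to time $\ell^2/4$, or to time $0$ if $\ell=L$. By (4.7) and Lemma 4.1, this part of the walk is $\epsilon$-Gaussian for any prescribed $\epsilon$, provided $\zeta$ is small and $L$ is large. So it ends in $B_{\ell/4}$ with probability at least some $p_1=p_1(d)>0$. Concatenating these stages, an optimal walk $M^+$ for $U^+$ from $(k,x)$ satisfies
$$\mathbf P[|M_0^+|\le L/4]\ge p_1^{\log_2\rho}.$$

Finally, $U_0(v^\circ)\le2\zeta L^2$. For $|v|\le L/4$, convexity and (4.6) give
$$U_0(v)\le\tfrac12U_0(v^\circ)+\tfrac12U_0^+(2v-v^\circ)\le0.6L^2\le U_0^+(v)-L^2/4.$$
Using $M^+$ in (2.2) for $U$, we get
$$U_k^+(x)-U_k(x)\ge\mathbf E(U_0^+-U_0)(M_0^+)\ge\tfrac14L^2p_1^{\log_2\rho}.$$
Together with (4.5), this proves the lemma. ∎

**4.5. Localization.** For a scale $r$, let $\rho$ be the largest scale below $r^{1/(4C_0+4)}$. Call $\mathcal C(z,r)$ *very good* if, for each lattice point $(k,x)\in\mathcal C(z,r/2)$:

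- $\mathcal C((k,x),\ell)$ is good for all scales $\ell\in[\rho,r]$;
- there is a well $(k-\rho^2,v_*)$ of range $\rho^2$ with $|v_*-x|\le\rho$.

This event depends only on points within horizontal distance $2r$ of $z$. It fails with probability $O(r^{-p})$ for every $p$. Indeed, $B(x,\rho)$ contains at least $\sqrt\rho/C$ sites which are independently wells of range $\sqrt\rho$, each with probability at least $p_0$. Each remaining condition concerns a scale at least $\sqrt\rho$, so a union bound applies.

**Lemma 4.7.** *Let $r$ be large and $\delta$ small. Let $U,U'$ be $\delta$-flat solutions on a very good cylinder $\mathcal C_r$, with $|U-U'|\le E$ there. Then $|U-U'-\mathfrak a|\le\theta^{2-\beta/2}E$ on $\mathcal C_{\theta r}$ for some affine function $\mathfrak a$.*

*Proof.* By Proposition 4.5, both solutions are $C(\delta+\rho^{-\beta})$-flat at every scale in $[\rho,r/2]$, around every lattice point of $\mathcal C_{r/2}$. By Lemma 4.1, their optimal $n$-step walks from $\mathcal C_{r/3}$ are $\epsilon_1$-Gaussian whenever $\rho\le\sqrt n\le r/(16A_1)$. Lemma 4.2 shows that an extremal triple $(k,x,y)$ has $|x-y|<\rho$.

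Take $n=\rho^2+1$, and let $M',M$ be the endpoints of optimal walks for $U'$ from $(k,x)$ and for $U$ from $(k,y)$. By Lemma 4.6, we can couple them so that $\mathbf P[M=M']\ge\rho^{-C_0}$. On this event $w_{k-n}(M')-w_{k-n}(M)=0$. So (4.2) gives
$$S+\Theta_k(x,y)\le(1-\rho^{-C_0})S+\mathbf E\Theta_{k-n}(M',M)+C\rho/r.$$
Hence $S\le C\rho^{C_0}(\rho/r)^{1/2}\le Cr^{-1/4}$. By Lemma 4.3, on $\mathcal C_{\theta r}$ the function $w$ is within $\theta^{5/2}+C\theta^{2-\beta/4}\le\theta^{2-\beta/2}$ of an affine function. ∎

Fix a large scale $L_0$. The *localization radius* $\mathcal R(z)$ is the least scale $L\ge L_0$ such that $\mathcal C(z,\ell)$ is very good for all scales $\ell\ge L$. Thus
$$\mathbb P[\mathcal R(z)>L]\le C_pL^{-p}\quad\text{for every }p.\tag{4.8}$$

**Proposition 4.8.** *Let $\delta$ be small, and let $\mathcal R(z)\le L\le r$ be scales. Any two $\delta$-flat solutions $U,U'$ on $\mathcal C(z,r)$ satisfy*
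$$\inf_{\mathfrak a\text{ affine}}\ \sup_{\mathcal C(z,L)}|U-U'-\mathfrak a|\le CL^2(\delta+r^{-\beta})^{1/2}.$$

*Proof.* Let $s\in[L,r]$ be a scale. By Proposition 4.5, $U-U'$ is within $C(\delta+s^{-\beta})s^2$ of an affine function on $\mathcal C(z,s)$. The same proposition allows us to iterate Lemma 4.7 from $s$ down to $L$. This gives the bound
$$CL^2(s/L)^{\beta/2}(\delta+s^{-\beta}).$$
Take $s$ to be the scale in $[L,r]$ nearest to $\delta^{-1/\beta}$. ∎

## 5 Proofs of main results

Fix $j\in\{0,\dots,d-1\}$. For $z=(k,v)$, let $N(U,z)$ count the $j$-faces of $U_k$ whose centroid lies above $v+[0,1)^m$. Put
$$\Pi_L(z):=\big(\#(\omega_k\cap(B(v,L)\times[0,L^2]))\big)^d.$$

Suppose that a weighted solution $U$ is $10^{-3}$-flat on $\mathcal C(z,L)$, with $L\ge L_0$. By Lemma 3.1(a) and the resulting bound on $U_k-U_{k-1}$, the function $U_k$ agrees above $B(v,L/2)$ with the lower hull of the lifts of the points counted in $\Pi_L(z)$. Hence
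$$N(U,z)\le\Pi_L(z).\tag{5.1}$$
Only the times $k-1$ and $k$ are used here.

**5.1. Proof of Theorem 1.** Put $W^n_k:=\Phi_k\cdots\Phi_{1-n}Q$, so that $W_0^n$ has the law of $W_n$. Fix a lattice point $z$. By Lemma 3.3 and the Borel–Cantelli lemma, almost surely, for all large scales $r$, the solutions $W^n$ with $2r^2\le n\le8r^2$ are $Cr^{-2\beta}$-flat on $\mathcal C(z,r)$.

By Proposition 4.8, for $L\ge\mathcal R(z)$ these solutions agree on $\mathcal C(z,L)$ up to affine functions and an error $CL^2r^{-\beta/2}$. The errors are summable over $r$. So $W^n$ converges almost surely, modulo affine functions of $v$, to a limit $W^\infty=(W_k^\infty)_{k\in\mathbb Z}$. By Proposition 4.5,
$$W^\infty\text{ is }CL^{-\beta}\text{-flat on }\mathcal C(z,L)\quad\text{for all scales }L\ge\mathcal R(z).\tag{5.2}$$

Locally only finitely many lifts matter, so $W_k^\infty=\Phi_kW^\infty_{k-1}$. Modulo affine functions, $W^\infty$ commutes with shifts of $\omega$ in space and time, and $W^\infty_{k-1}$ is independent of $\omega_k$. The lifts defining $W_k^\infty$ are therefore almost surely in general position. Small vertical perturbations of finitely many points in general position do not change the faces of their lower hull. Hence
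$$N(W^n,0)\to N(W^\infty,0)\quad\text{almost surely.}$$

Uniformly in $n$, the flatness needed in (5.1) holds for $W^n$ at scale $L$ except with probability $O(L^{-p})$. For $L\ge\sqrt n$ this is Lemma 3.3. For smaller $L$ it follows from Lemma 3.3, Proposition 4.5 and (4.8). So $N(W^n,0)$ is bounded in $L^2$, and
$$\nu_j(n)\to F_{j,d}:=\mathbb EN(W^\infty,0)<\infty.$$

A point $(v,h)$ added to $\omega_n$ gives a vertex precisely when $h<(W_n-W_{n-1})(v)$. The Mecke formula yields $\nu_0(n)=e_n-e_{n-1}$. Taking Cesàro means gives $F_{0,d}=c_*=1/\alpha$. Every vertex lies in a $j$-face, and each $j$-face has $j+1$ vertices. Thus $F_{j,d}\ge F_{0,d}/(j+1)>0$. ∎

**5.2. Proof of Theorem 2.** For a scale $\ell$, let $\mathcal U_\ell(z)$ be the set of $\ell^{-\beta/2}$-flat weighted solutions on $\mathcal C(z,\ell)$ with $|b-1|\le\ell^{-3}$. By Lemma 3.1(c), each member is within $C/\ell$ of a solution. Proposition 4.8 and (5.2) show that almost surely, for every $L$,
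$$\sup_{U\in\mathcal U_\ell(z)}\ \inf_{\mathfrak a}\ \sup_{\mathcal C(z,L)}|U-W^\infty-\mathfrak a|\longrightarrow0\quad\text{as }\ell\to\infty.\tag{5.3}$$

Fix a large $\ell$, and apply Lemma 3.4 with $\delta\le\ell^{-3}$. By Proposition 4.5, w.o.p., for all $z$ in that lemma,
$$\mathcal R(z)\le\ell\quad\Longrightarrow\quad U^{(\lambda)}/b_z\in\mathcal U_\ell(z).\tag{5.4}$$
Take $z=(k,0)$, and let first $\lambda$ and then $\ell$ tend to infinity. The theorem follows from (4.8), (5.3) and stationarity. ∎

**5.3. Proof of Theorem 4.** Let $\mathcal G_\ell(z)$ be the event that $\mathcal U_\ell(z)$ is nonempty and $N(\cdot,z)$ is constant on it. Let $\xi_\ell(z)$ be this constant on $\mathcal G_\ell(z)$, and zero otherwise. Both depend only on $\omega$ in $\mathcal C(z,\ell)$. By (5.2), (5.3) and general position, almost surely $\mathcal G_\ell(z)$ holds and $\xi_\ell(z)=N(W^\infty,z)$ for all large $\ell$.

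Put $Y_{L_0}(z):=\Pi_{L_0}(z)$. For scales $L>L_0$, put
$$Y_L(z):=\Pi_L(z)\,\mathbf 1\{\mathcal C(z,L/2)\text{ is not very good}\}.$$
Then $Y_L(z)$ depends only on points within horizontal distance $CL$ of $z$. Its $L^p$ norms decay faster than any power of $L$. Also $\Pi_{\mathcal R(z)}(z)=Y_{\mathcal R(z)}(z)$.

For large $\ell$ we have $\xi_\ell(z)\le\Pi_{\mathcal R(z)}(z)$. If $\mathcal R(z)\le\ell$, this follows from (5.1) applied to $W^\infty$. Otherwise it follows from (5.1) at scale $\ell$. Define
$$D_\ell(z):=\mathbf 1_{\mathcal G_\ell(z)^c}\sum_{L\le\ell}Y_L(z)+\sum_{L>\ell}Y_L(z).$$
By dominated convergence, we may fix $\ell$ such that
$$|\mathbb E\xi_\ell-F_{j,d}|+\mathbb ED_\ell\le\epsilon.$$

Fix $x\in\Sigma_t$ and apply Lemma 3.4 with a small $\delta\le\ell^{-3}$. By (4.8), w.o.p. $\mathcal R(z)\le r$ for all $z$ in that lemma. Proposition 4.5 and (5.1) then give $N(U^{(\lambda)},z)\le\Pi_{\mathcal R(z)}(z)$, since dividing by $b_z$ does not change face counts. Together with (5.4), this yields
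$$|N(U^{(\lambda)},z)-\xi_\ell(z)|\le D_\ell(z).\tag{5.5}$$

Let $X(v)$, $v\in\mathbb Z^m$, be a stationary field with range of dependence $CL$. Let $|g_v|\le1$ be deterministic and supported on $O(R^m)$ sites. Splitting the sites into $O(L^m)$ independent families gives
$$\Big\|\sum_vg_v\big(X(v)-\mathbb EX(v)\big)\Big\|_p\le C_pL^mR^{m/2}\|X(0)\|_p.$$
Apply this, for fixed $k$, to $\xi_\ell$ and to each term of $D_\ell$. The bounds are summable in $L$. Hence w.o.p. the weighted sums of $\xi_\ell$ and $D_\ell$ are within $R^{3m/4}$ of their means, simultaneously for the $O(R^2)$ values of $k$.

The measure $\Omega_t$ is affine invariant when $\phi$ transforms as a density. In the coordinates of (1.4), its density with respect to $dy$ is continuous and equals one at $x$. Choose a neighborhood of $x$, within the region covered by Lemma 3.4, on which this density is within $\epsilon$ of one.

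Let $g\ge0$ be continuous and supported in this neighborhood, and let $\epsilon'>0$. By (1.1), w.o.p. a centroid counted in $N(U^{(\lambda)},(k,v))$ is, in the original coordinates, within any prescribed distance of $(v/R,\Psi(k/R^2,v/R))$. Sum (5.5) with weights $g(v/R,\Psi(t,v/R))$. We find that w.o.p., for all $k$ with $k/R^2$ sufficiently close to $t$,
$$\Big|R^{-m}\int g\,d\mu^j_{\lambda,k}-F_{j,d}\int g\,d\Omega_t\Big|\le C\epsilon\int g\,d\Omega_t+\epsilon',$$
where $C$ depends only on $d$.

Finitely many such neighborhoods cover $\Sigma_t$. By (1.1), w.o.p. they also cover $\partial K_{\lambda,k}$ when $k/R^2$ is close to $t$. A partition of unity, applied to the positive and negative parts of a general $g$, completes the proof. ∎

**5.4. Proof of Corollary 1.** (a) Andrews [1] proved that the flow starting from any convex body is smooth, with positive curvature, at positive times. It contracts to a point $x_*$ at a finite time $T$, and after rescaling it converges to an ellipsoid.

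Its arrival time $H$ is therefore a smooth solution of (1.2) in $\operatorname{int}K\setminus\{x_*\}$, with $DH\ne0$. Near $x_*$, the difference $T-H(x)$ is comparable to $|x-x_*|^{2d/(d+1)}$, and this exponent lies in $(1,2)$. So no $C^2$ function touches $H$ from below at $x_*$, and any that touches from above has zero gradient there. Thus $H$ is the viscosity solution of (1.2), and (a) follows.

(b) The preceding proofs use only (1.1), equation (1.2) near $\Sigma_t$, and local Hölder continuity of $\phi$. The given $H$ solves (1.2) away from the origin, so it suffices to prove (1.1). In this subsection $B_a$ is a ball in $\mathbb R^d$. We use that convex layers increase when points are added.

For $a\ge1$, dominate $\mathcal P_\lambda\cap(B_{4a}\setminus B_a)$ by a uniform Poisson process on $B_{4a}$ with mean size
$$n_a:=\max\big(Ca^d\phi(a)\lambda,\sqrt\lambda\big).$$
By (1.1) for the ball, w.o.p. some layer of this process, of index at most $Cn_a^{2/(d+1)}$, lies in $B_{2a}$ and contains $B_a$ in its interior. Adding points of $B_a$ does not affect that layer. Hence, once a layer of $\mathcal P_\lambda$ lies in $B_{4a}$, at most $Cn_a^{2/(d+1)}$ further steps bring it into $B_{2a}$.

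W.o.p. $\mathcal P_\lambda\subset B_\lambda$. Sum over the scales $a\in[a_0,\lambda]$. For $a_0$ large in terms of $\epsilon$, w.o.p. all points outside $B_{2a_0}$ are removed in $\epsilon R^2$ steps. The depth functions of $\mathcal P_\lambda$ and $\mathcal P_\lambda\cap B_{2a_0}$ then differ by at most $\epsilon R^2$. The latter process satisfies (1.1) with limit $(H-H|_{\partial B_{2a_0}})_+$. Letting $a_0\to\infty$ proves (1.1) for $\mathcal P_\lambda$. ∎

## References

[1] B. Andrews, Contraction of convex hypersurfaces by their affine normal, *J. Differential Geom.* 43 (1996).

[2] S. Armstrong and C. Smart, Quantitative stochastic homogenization of convex integral functionals, *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[3] M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization II, *Comm. Pure Appl. Math.* 42 (1989).

[4] Y. Bakhtin, E. Cator and K. Khanin, Space-time stationary solutions for the Burgers equation, *J. Amer. Math. Soc.* 27 (2014).

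[5] G. Barles and P. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).

[6] N. Berger, M. Cohen, J.-D. Deuschel and X. Guo, An elliptic Harnack inequality for difference equations with random balanced coefficients, *Ann. Probab.* 50 (2022).

[7] J. Calder and C. Smart, The limit shape of convex hull peeling, *Duke Math. J.* 169 (2020).

[8] P. Calka and G. Quilan, Limit theory for the first layers of the random convex hull peeling in the unit ball, *Probab. Theory Related Fields* 187 (2023).

[9] P. Calka and G. Quilan, Limit theory for the first layers of the random convex hull peeling in a simple polytope, arXiv:2410.05868.

[10] P. Calka, T. Schreiber and J. E. Yukich, Brownian limits, local limits and variance asymptotics for convex hulls in the ball, *Ann. Probab.* 41 (2013).

[11] P. Calka and J. E. Yukich, Variance asymptotics and scaling limits for Gaussian polytopes, arXiv:1403.1010.

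[12] K. Dalal, Counting the onion, *Random Structures Algorithms* 24 (2004).

[13] H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990).

[14] T. Lindvall and L. C. G. Rogers, Coupling of multidimensional diffusions by reflection, *Ann. Probab.* 14 (1986).

[15] H. Luiro and M. Parviainen, Regularity for nonlinear stochastic games, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018).

[16] A. Marynych and M. Sadok, Peelings and wrappings of families of convex sets with applications to strongly convex sets generated by random samples, arXiv:2606.30617.

[17] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).
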